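\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\bc}{\mathbf c}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\inc}{inc}

\title[Explicit Ramsey graphs]{Explicit Ramsey graphs showing\\ $r(5,t)\ge t^{3-\varepsilon}$ and $r(3,t)\ge t^{2-\varepsilon}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every fixed $\varepsilon>0$ and all large $t$, we construct an explicit $K_5$-free graph with at least $t^{3-\varepsilon}$ vertices and no independent set of size $t$. The best previous exponents were $7/4$ for an explicit graph and $20/11-\varepsilon$ for a deterministic polynomial time algorithm. The same method gives explicit triangle-free graphs with at least $t^{2-\varepsilon}$ vertices and no independent set of size $t$. This improves Alon's exponent $3/2$ and is optimal up to $\varepsilon$. In both cases adjacency can be decided in time polynomial in $\log t$.
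\end{abstract}

\maketitle

\section{Introduction}

The Ramsey number $r(s,t)$ is the least $N$ such that every graph on $N$ vertices contains a $K_s$ or an independent set of size $t$. For fixed $s\ge3$ it is now known that $r(s,t)=t^{s-1-o(1)}$. The lower bound is due to Erd\H{o}s \cite{Erdos} for $s=3$, to Mattheus and Verstraete \cite{MV} for $s=4$, and to Brada\v{c} \cite{Bradac} in general. All these proofs are probabilistic.

The known constructive lower bounds are much weaker. Their exponents of $t$ are as follows.
\begin{itemize}
\item For $s=3$, Alon \cite{Alon} obtained $3/2$ in 1994.
\item For $s=4,5,6$, Kostochka, Pudl\'ak and R\"odl \cite{KPR} obtained $8/5$, $5/3$ and $2$.
\item For $s=4$, Han, Ihringer and Van Maldeghem \cite{HIV} improved this to $5/3$.
\item For $s=5$, Kandasamy, Zhou and Segal \cite{KZS} obtained $7/4$ with an explicit graph, and $20/11-\varepsilon$ with a deterministic polynomial time algorithm.
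\item Ihringer and Mattheus \cite{IM} obtained an exponent above $2$ for $s=33$. Verbeken \cite{Verbeken} obtained $2.0539\ldots$ for $s=16$, and $(1+o(1))s/(2\log_2s)$ for large $s$.
\end{itemize}
To our knowledge, no constructive exponent above $2$ was known for any $s\le15$. We prove the following.

\begin{theorem}\label{main}
Fix $\varepsilon>0$. For all sufficiently large $t$ there are
\begin{enumerate}
\item[(a)] an explicit $K_5$-free graph on at least $t^{3-\varepsilon}$ vertices, and
\item[(b)] an explicit triangle-free graph on at least $t^{2-\varepsilon}$ vertices,
\end{enumerate}
each with independence number less than $t$. In each case the vertex set consists of all but a $o(1)$ fraction of the binary strings of some length $O(\log t)$. Membership in the vertex set and adjacency can be decided deterministically in time $(\log t)^{O_\varepsilon(1)}$. In particular, the whole graph can be written down in time polynomial in $t$.
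\end{theorem}

Part (a) improves both main theorems of \cite{KZS}. It does not reach the true exponent $4$. Up to $\varepsilon$, it matches the exponent of Spencer's probabilistic bound \cite{Spencer}, which was the best known by any method before \cite{Bradac}. Part (b) is optimal up to $\varepsilon$, since $r(3,t)\le\binom{t+1}2$. By monotonicity in $s$, the constructive exponents for small $s$ change as follows.
\[
\begin{array}{c|ccccc}
s&3&4&5&6,\dots,15&16\\ \hline
\text{previous}&3/2&5/3&20/11-\varepsilon&2&2.0539\ldots\\
\text{Theorem \ref{main}}&2-\varepsilon&2-\varepsilon&3-\varepsilon&3-\varepsilon&3-\varepsilon
\end{array}
\]

\subsection*{Outline and sources of the ideas}
We partition the vertex set into \emph{cells} in $q$ different ways, where $q$ is a very small power of $t$. In each cell we place a blow-up of a small graph $T$ with no short odd cycles. We then delete some edges by a local rule, which destroys all the forbidden cliques.

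The partitions have two properties. First, they come from a variant of the Parvaresh--Vardy code \cite{PV}. The polynomial argument of Guruswami, Umans and Vadhan \cite{GUV} then shows that any $t$ vertices cover a large part of $T$ inside some cell. Second, all bounded configurations of points and cells are as sparse as they would be for random partitions. This shows that the deletion rule cannot remove all the edges supplied by the first property. The two properties are compatible because the argument of \cite{GUV} uses only the degrees of the defining polynomials and their residues modulo one irreducible polynomial. We are free to add generic multiples of that polynomial.

Overlaying random blow-ups and then deleting edges is the approach of Hefty, Horn, King and Pfender \cite{HHKP} to $r(3,t)$. Placing bipartite graphs in the blocks of a sparse set system is familiar from \cite{MV} and earlier work. The use of extractor-type objects to go beyond eigenvalue bounds is due to Wigderson and Zuckerman \cite{WZ}. The graph $T$ is the odd-girth version of Alon's graph \cite{Alon,AK}. The use of generic polynomials follows Bukh's random algebraic method \cite{Bukh}. As in Verbeken \cite{Verbeken}, we make it explicit by counting dimensions and taking the coefficients to be powers of one field element.

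\section{The construction}\label{construction}

Fix $k\in\{2,3\}$ and an integer $b\ge2$. We construct a $K_{2k-1}$-free graph. Put
\begin{gather*}
C=20b,\qquad \Delta=27C^2,\qquad e=13C^2+2,\qquad a=(2e+11)C^2+1,\\
\ell=5a,\qquad m=b\ell,\qquad n=m+\ell,\qquad D=km-\ell=(k-1/b)m.
\end{gather*}
Fix an irreducible polynomial $M\in\F_2[X]$ of degree $D$. Let
\[
q=2^h,\qquad h\equiv1\pmod D,\qquad Q=q^a.
\]
Throughout, $h$ is sufficiently large in terms of $k$, $b$ and $M$, and implied constants do not depend on $h$. Since $\gcd(h,D)=1$, the polynomial $M$ is irreducible over $\F_q$. In particular it has no root in $\F_q$.

\subsection*{The label graph}
Let $\Gamma=\F_Q^5$, and let $\Tr\colon\F_Q\to\F_2$ be the trace. Put
\[
\phi(\zeta)=(\zeta,\zeta^3,\zeta^5,\zeta^7,\zeta^9),\qquad
W_i=\{\phi(\zeta):\zeta\in\F_Q^*,\ \Tr(\zeta^{11})=i\}\quad(i=0,1).
\]
The sets $W_0,W_1$ are disjoint. The graph $T$ has vertex set $\Gamma$, and $y,y'$ are adjacent when $y+y'\in W_0+W_1$. We identify $\F_q^\ell$ with $\Gamma$ by writing the elements of both as binary strings of length $h\ell$.

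\subsection*{Keys, labels and cells}
Let $g_0,\dots,g_{n-1}$ be polynomials of total degree at most $\Delta$ in the variables $x=(x_0,\dots,x_{D-1})$ and $X$. Together they have $J=n\binom{\Delta+D+1}{D+1}$ coefficients, which we list in a fixed order as $\bc=(c_0,\dots,c_{J-1})$. Choose $\theta$ with $\F_q=\F_2(\theta)$ and set
\begin{equation}\label{coeff}
c_j=\theta^{B^j},\qquad\text{where }B=\lfloor h^{1/J}\rfloor.
\end{equation}
For $0\le i<n$ define
\begin{equation}\label{fi}
f_i(x,X)=\sum_{j=0}^{D-1}x_jX^{j2^i}+M(X)\,g_i(x,X).
\end{equation}
We call the elements of $\F_q^D$ \emph{points} and the elements of $\F_q$ \emph{seeds}. The \emph{key} and the \emph{label} of a point $x$ at a seed $\sigma$ are
\[
\kappa_\sigma(x)=\bigl(f_i(x,\sigma)\bigr)_{0\le i<m}\in\F_q^m,\qquad
\lambda_\sigma(x)=\bigl(f_i(x,\sigma)\bigr)_{m\le i<n}\in\Gamma.
\]
A \emph{cell with seed $\sigma$} is a pair $(\sigma,y)$ with $y\in\F_q^m$. It \emph{contains} the points $x$ with $\kappa_\sigma(x)=y$. For distinct points $x,x'$ let
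\[
A(x,x')=\{\sigma\in\F_q:\kappa_\sigma(x)=\kappa_\sigma(x')\}.
\]
A seed $\sigma$ \emph{supports} the pair $xx'$ if $\sigma\in A(x,x')$ and the labels $\lambda_\sigma(x),\lambda_\sigma(x')$ are adjacent in $T$.

\begin{definition}\label{graph}
A pair $uv$ of distinct points is \emph{blocked} if at least one of the following holds.
\begin{enumerate}
\item[(B1)] Some point $w\notin\{u,v\}$ satisfies $|A(u,w)\cup A(v,w)|\ge k$.
\item[(B2)] We have $k=3$, and there are points $w^1,w^2,w^3$ with the following property. The five points $u,v,w^1,w^2,w^3$ are distinct, and each of their nine pairs other than $uv$ lies in a cell containing none of the other three points.
\end{enumerate}
The graph $G$ has vertex set
\[
V=\{x\in\F_q^D:|A(x,x')|\le k-1\text{ for every point }x'\ne x\}.
\]
Two vertices are adjacent in $G$ if their pair is supported by some seed and is not blocked.
\end{definition}

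\begin{theorem}\label{precise}
The graph $G$ is $K_{2k-1}$-free, has $q^D-O(q^{D-1})$ vertices, and satisfies $\alpha(G)<q^n$.
\end{theorem}

The three assertions are Proposition \ref{clique}, Lemma \ref{sparse}(i) and Proposition \ref{indep}. We deduce Theorem \ref{main} in Section \ref{explicit}.

\section{Three lemmas}

\subsection{The label graph}
For $Y\subseteq\Gamma$ write $\mu(Y)=|Y|/|\Gamma|$.

\begin{lemma}\label{label}
\begin{enumerate}
\item[(i)] The graph $T$ has no closed walk of length $3$ or $5$.
\item[(ii)] We have $|W_0|,|W_1|\ge Q/3$.
\item[(iii)] Let $i,j\in\{0,1\}$, possibly equal. Let $z\in\Gamma$, $\gamma\in W_i$ and $\gamma'\in W_j$ be independent and uniform. Then for every $Y\subseteq\Gamma$,
\[
\bigl|\Prob(z+\gamma\in Y,\ z+\gamma'\in Y)-\mu(Y)^2\bigr|\le900\,\mu(Y)/Q.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Such a walk gives a vanishing sum of at most ten vectors $\phi(\zeta)$, an odd number of which come from $W_0$. Cancel equal terms in pairs. We are left with a nonempty set $S\subseteq\F_Q^*$ such that $|S|\le10$ and $\sum_{\zeta\in S}\zeta^j=0$ for $j=1,3,5,7,9$. By squaring, this holds for all $1\le j\le10$. This contradicts the invertibility of the Vandermonde matrix $(\zeta^j)_{\zeta\in S,\,1\le j\le|S|}$.

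(ii) Let $\psi(\zeta)=(-1)^{\Tr\zeta}$. Weil's bound \cite[Theorem 5.38]{LN} states that
\[
\Bigl|\sum_{\zeta\in\F_Q}\psi(P(\zeta))\Bigr|\le(\deg P-1)\sqrt Q
\]
for every $P\in\F_Q[X]$ of odd degree. Hence
\[
|W_i|=\frac12\sum_{\zeta\ne0}\bigl(1+(-1)^i\psi(\zeta^{11})\bigr)\ge\frac{Q-2-10\sqrt Q}2\ge\frac Q3.
\]

(iii) Let $\chi$ be a nontrivial character of $\Gamma$. Then $\chi(\phi(\zeta))=\psi(P(\zeta))$ for some $P$ of odd degree at most $9$. So
\[
\Bigl|\sum_{\gamma\in W_i}\chi(\gamma)\Bigr|
=\frac12\Bigl|\sum_{\zeta\ne0}\Bigl(\psi(P(\zeta))+(-1)^i\psi\bigl(P(\zeta)+\zeta^{11}\bigr)\Bigr)\Bigr|\le9\sqrt Q+1.
\]
By (ii), $|\E\chi(\gamma)|\le30/\sqrt Q$, and the same holds for $\gamma'$. Expand the indicator function of $Y$ as $\sum_\chi\beta_\chi\chi$. The probability in question equals $\sum_\chi\beta_\chi^2\,\E\chi(\gamma)\,\E\chi(\gamma')$. The trivial character contributes $\mu(Y)^2$, and $\sum_\chi\beta_\chi^2=\mu(Y)$ by Parseval's identity.
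\end{proof}

\subsection{Expansion}
The next proof adapts the argument of \cite{GUV}. It works for every choice of $\bc\in\F_q^J$.

\begin{lemma}\label{expansion}
Let $I\subseteq\F_q^D$ with $|I|\ge q^n$. There are a seed $\sigma$ and a set $U\subseteq I$ with $|U|\ge q^{\ell-1}$ such that $\kappa_\sigma$ is constant on $U$ and $\lambda_\sigma$ is injective on $U$.
\end{lemma}

\begin{proof}
Each $f_i$ has degree at most $\Lambda=2^nD+\Delta$ in $X$. Put $L=\lfloor q/(1+n\Lambda)\rfloor$ and
\[
N=\{(\sigma,f_0(x,\sigma),\dots,f_{n-1}(x,\sigma)):x\in I,\ \sigma\in\F_q\}\subseteq\F_q^{n+1}.
\]
We claim that $|N|\ge L^{n+1}$. Suppose not. By linear algebra, some nonzero $F\in\F_q[X,Y_0,\dots,Y_{n-1}]$ of degree less than $L$ in each variable vanishes on $N$. As $M$ has no root in $\F_q$, we may divide by a power of $M(X)$ and assume that $M(X)\nmid F$.

For $x\in I$, the polynomial $F(X,f_0(x,X),\dots,f_{n-1}(x,X))$ vanishes on $\F_q$ and has degree at most $(L-1)(1+n\Lambda)<q$. So it is the zero polynomial.

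Let $\xi\in\F_{2^D}$ be a root of $M$, and put $z_x=\sum_jx_j\xi^j$. Since $\xi$ has degree $D$ over $\F_q$, the map $x\mapsto z_x$ is injective on $\F_q^D$. Since $h\equiv1\pmod D$, we have $\xi^q=\xi^2$. Therefore
\[
f_i(x,\xi)=\sum_jx_j\xi^{j2^i}=z_x^{q^i}.
\]
It follows that $z_x$ is a root of
\[
F^*(Z)=F(\xi,Z,Z^q,\dots,Z^{q^{n-1}})
\]
for every $x\in I$. Now $F(\xi,Y_0,\dots,Y_{n-1})\ne0$ because $M\nmid F$. As $L\le q$, the substitution $Y_i=Z^{q^i}$ sends its distinct monomials to distinct powers of $Z$, all with exponent less than $q^n$. Thus $F^*$ is nonzero of degree less than $q^n$. This contradicts $|I|\ge q^n$ and proves the claim.

For large $q$ we get $|N|\ge q^n$. So at least $q^{n-m-1}=q^{\ell-1}$ elements of $N$ have the same first $m+1$ coordinates, that is, the same seed and key. Their labels are distinct. Form $U$ by choosing one corresponding point of $I$ for each.
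\end{proof}

\subsection{Sparsity}
For a set $S$ of points and a set $\cL$ of cells, let $\inc(S,\cL)$ be the number of pairs consisting of a point of $S$ and a cell of $\cL$ that contains it.

\begin{lemma}\label{sparse}
\begin{enumerate}
\item[(i)] We have $|V|=q^D-O(q^{D-1})$.
\item[(ii)] Let $S\subseteq\F_q^D$ with $|S|\le3C^2$. Let $\cL$ be a set of cells that uses at most nine different seeds. Then
\[
\inc(S,\cL)\le(k-1/b)|S|+|\cL|+1.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\K$ be the algebraic closure of $\F_2$. We first show that the coefficients \eqref{coeff} are generic in the following sense.
\begin{itemize}
\item[(G)] A fixed nonzero polynomial $R$ in $J$ variables over $\K$ does not vanish at \eqref{coeff} when $h$ is large.
\end{itemize}
Replacing $R$ by the product of its Galois conjugates, we may assume that its coefficients lie in $\F_2$. Once $B>\deg R$, the polynomial $R(X,X^B,\dots,X^{B^{J-1}})\in\F_2[X]$ is nonzero and has degree less than $B^J\le h$. So $\theta$, which has degree $h$ over $\F_2$, is not a root. This proves (G).

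Now let $\bc$ vary over $\K^J$, and use \eqref{fi} to define $\kappa_\sigma(x)$ for all $x\in\K^D$ and $\sigma\in\K$. A \emph{pattern} consists of integers $1\le p\le3C^2$ and $1\le d\le9$, together with partitions $\Pi_1,\dots,\Pi_d$ of $\{1,\dots,p\}$. Its \emph{cost} is $\rho=\sum_j(p-|\Pi_j|)$, where $|\Pi_j|$ is the number of parts. A \emph{realization} of the pattern is a tuple
\[
(\bc,x^1,\dots,x^p,\sigma_1,\dots,\sigma_d)\in\K^J\times(\K^D)^p\times\K^d
\]
such that the $x^i$ are distinct, the $\sigma_j$ are distinct and are not roots of $M$, and
\begin{equation}\label{equalities}
\kappa_{\sigma_j}(x^i)=\kappa_{\sigma_j}(x^{i'})\quad\text{whenever $i,i'$ lie in the same part of $\Pi_j$.}
\end{equation}
The realizations form a locally closed set $\Omega$, which does not depend on $h$.

Fix such $x^i$ and $\sigma_j$. The $pd\le\Delta$ pairs $(x^i,\sigma_j)$ are distinct elements of $\K^{D+1}$. For each of them, some product of $pd-1$ affine functions vanishes at all the others but not at it. So polynomials of degree at most $\Delta$ take arbitrary values at these pairs. Since $M(\sigma_j)\ne0$, the affine map
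\[
\K^J\to(\K^m)^{pd},\qquad\bc\mapsto\bigl(\kappa_{\sigma_j}(x^i)\bigr)_{i,j}
\]
is surjective. Hence \eqref{equalities} defines an affine subspace of $\K^J$ of codimension $m\rho$. By the theorem on the dimension of fibers,
\begin{equation}\label{dimension}
\dim\Omega\le J+pD+d-m\rho.
\end{equation}

(i) Take $p=2$ and $d=k$, and let each partition have one part. Then $\rho=k$, and \eqref{dimension} gives $\dim\Omega\le J+D+k-\ell<J+D$. So some nonzero polynomial $R(\bc,x^1)$, independent of $h$, vanishes on $\Omega$. Regard $R$ as a polynomial in $x^1$, and apply (G) to one of its nonzero coefficients. It follows that $R$ remains a nonzero polynomial in $x^1$ after the substitution \eqref{coeff}. This polynomial has bounded degree and vanishes on $\F_q^D\setminus V$. The Schwartz--Zippel lemma gives $|\F_q^D\setminus V|=O(q^{D-1})$.

(ii) If a pattern has $m\rho>pD+d$, then $\dim\Omega<J$, so some nonzero polynomial in $\bc$ vanishes on $\Omega$. There are finitely many patterns. By (G), for large $h$ every pattern that has a realization with the coefficients \eqref{coeff} satisfies
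\[
\rho\le(pD+d)/m\le(k-1/b)p+1.
\]
We may assume that $S$ and $\cL$ are nonempty. Each seed $\sigma$ used by $\cL$ partitions $S$ according to the value of $\kappa_\sigma$. This gives a realized pattern with $p=|S|$. A cell of $\cL$ containing $j\ge1$ points of $S$ contributes $j-1$ to its cost. So $\inc(S,\cL)-|\cL|\le\rho$, as required.
\end{proof}

\section{Cliques}

\begin{proposition}\label{clique}
The graph $G$ is $K_{2k-1}$-free.
\end{proposition}

\begin{proof}
Suppose that $H$ is a clique with $2k-1$ vertices. For any seed $\sigma$, the pairs of $H$ supported by $\sigma$ form a graph that $\lambda_\sigma$ maps homomorphically to $T$. By Lemma \ref{label}(i) this graph has no cycle of length $3$ or $5$. Since $|H|\le5$,
\begin{equation}\label{bip}
\text{the pairs of $H$ supported by any one seed form a bipartite graph.}
\end{equation}
No pair of $H$ satisfies (B1), so
\begin{equation}\label{union}
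|A(x,y)\cup A(x,z)|\le k-1\quad\text{for all distinct }x,y,z\in H.
\end{equation}

If $k=2$, then by \eqref{union} the three pairs of $H$ are supported by the same seed. This contradicts \eqref{bip}. From now on let $k=3$.

Suppose first that $|A(x,y)|=1$ for every pair of $H$. If a cell contained three points of $H$, its seed would support all three of their pairs, contrary to \eqref{bip}. So each pair of $H$ lies in a cell containing no other point of $H$. Then every pair of $H$ satisfies (B2), a contradiction.

Hence some pair $uv$ of $H$ has $A(u,v)=\{\sigma,\tau\}$ with $\sigma\ne\tau$, and we may assume that $\tau$ supports $uv$. Let $w\in H\setminus\{u,v\}$. By \eqref{union}, both $A(u,w)$ and $A(v,w)$ are subsets of $\{\sigma,\tau\}$. If $\kappa_\sigma(w)$ differed from $\kappa_\sigma(u)=\kappa_\sigma(v)$, then $\tau$ would support $uw$ and $vw$ as well as $uv$, contrary to \eqref{bip}. So $\kappa_\sigma$ is constant on $H$.

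By \eqref{bip} there are three vertices $x,y,z\in H$ no two of which form a pair supported by $\sigma$. Let $\tau'\ne\sigma$ support $xy$. Then $A(x,y)=\{\sigma,\tau'\}$, and \eqref{union} shows that $A(x,z)$ and $A(y,z)$ are subsets of $\{\sigma,\tau'\}$. So $\tau'$ supports all three pairs, contrary to \eqref{bip}.
\end{proof}

\section{Independent sets}

We first show that the set $U$ of Lemma \ref{expansion} contains a homogeneous complete bipartite graph of supported pairs. We then show that the pairs of such a graph cannot all be blocked.

\begin{lemma}\label{grid}
Let $\sigma$ be a seed, and let $U\subseteq V$ with $|U|\ge q^{\ell-1}$. Suppose that $\kappa_\sigma$ is constant on $U$ and $\lambda_\sigma$ is injective on $U$. Color the ordered pairs of $U$ that are supported by $\sigma$ with at most $q^{10}$ colors. Then there are distinct $u_1,\dots,u_C,v_1,\dots,v_C\in U$ and a set $Z$ of seeds such that
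\begin{enumerate}
\item[(i)] all the pairs $(u_i,v_j)$ are supported by $\sigma$ and have the same color;
\item[(ii)] $A(x,y)=Z$ for any two distinct $x,y$ among these $2C$ points.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $U$ with $\lambda_\sigma(U)\subseteq\Gamma$, so that $\mu(U)\ge1/q$. Choose $z\in\Gamma$, $\gamma_1,\dots,\gamma_C\in W_0$ and $\gamma_1',\dots,\gamma_C'\in W_1$ independently and uniformly. Put
\[
u_i=z+\gamma_i,\qquad v_j=z+\gamma_j'.
\]
Then $u_i$ and $v_j$ are always adjacent in $T$. So if both lie in $U$, they form a pair supported by $\sigma$.

For $Y\subseteq U$, let $\cE_Y$ be the event that all $2C$ elements lie in $Y$ and all the pairs $(u_i,v_j)$ have the same color. We claim that
\begin{equation}\label{jensen}
\Prob(\cE_Y)\ge\bigl(\mu(Y)^2q^{-11}\bigr)^{C^2}\quad\text{whenever }\mu(Y)\ge q^{-e}.
\end{equation}
Since $Q=q^a$ with $a>e$, Lemma \ref{label}(iii) gives $\Prob(u_1,v_1\in Y)\ge\mu(Y)^2/q$. Choose a most likely color of $(u_1,v_1)$ on this event. Let $\Phi_z(\gamma,\gamma')$ be the indicator that $(z+\gamma,z+\gamma')$ lies in $Y^2$ and has this color. Then $\E\,\Phi_z(\gamma_1,\gamma_1')\ge\mu(Y)^2q^{-11}$. For fixed $z$, two applications of Jensen's inequality give
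\begin{align*}
\E\prod_{i,j}\Phi_z(\gamma_i,\gamma_j')
&=\E_{\gamma_1,\dots,\gamma_C}\Bigl(\E_{\gamma'}\prod_i\Phi_z(\gamma_i,\gamma')\Bigr)^C\\
&\ge\Bigl(\E_{\gamma'}\bigl(\E_\gamma\Phi_z(\gamma,\gamma')\bigr)^C\Bigr)^C
\ge\bigl(\E_{\gamma,\gamma'}\Phi_z(\gamma,\gamma')\bigr)^{C^2}.
\end{align*}
Averaging over $z$ and applying Jensen's inequality again proves \eqref{jensen}.

\smallskip
\emph{Case 1: some cell with a seed $\tau\ne\sigma$ meets $U$ in a set $Y$ with $\mu(Y)\ge q^{-e}$.}
By \eqref{jensen},
\[
\Prob(\cE_Y)\ge q^{-(2e+11)C^2}=q/Q.
\]
By Lemma \ref{label}(ii), the probability that two of the $2C$ elements coincide is at most $3C^2/Q<q/Q$. So $\cE_Y$ has an outcome in which they are distinct. Any two distinct points $x,y\in Y$ satisfy $A(x,y)\supseteq\{\sigma,\tau\}$, and equality holds because $Y\subseteq V$ and $k\le3$. Take $Z=\{\sigma,\tau\}$.

\smallskip
\emph{Case 2: there is no such cell.}
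By \eqref{jensen}, $\Prob(\cE_U)\ge q^{-13C^2}$. Fix $\tau\ne\sigma$. The cells with seed $\tau$ partition $U$ into sets $Y$ with $\mu(Y)<q^{-e}$. By Lemma \ref{label}(iii), two specified elements among the $2C$ lie in a common part with probability at most
\[
\sum_Y\bigl(\mu(Y)^2+900\mu(Y)/Q\bigr)\le q^{-e}+900/Q\le2q^{-e}.
\]
The probability that this happens for some two elements and some $\tau\ne\sigma$ is at most
\[
2C^2\cdot q\cdot2q^{-e}=4C^2q^{-13C^2-1}<q^{-13C^2}.
\]
So $\cE_U$ has an outcome in which it never happens. In that outcome the $2C$ points are distinct, and (ii) holds with $Z=\{\sigma\}$.
\end{proof}

\begin{proposition}\label{indep}
We have $\alpha(G)<q^n$.
\end{proposition}

\begin{proof}
Suppose that $I\subseteq V$ is independent and $|I|\ge q^n$. Take $\sigma$ and $U\subseteq I$ from Lemma \ref{expansion}. Every ordered pair $(u,v)$ of $U$ supported by $\sigma$ is blocked. For each such pair choose one witness to this, and color the pair as follows.
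\begin{itemize}
\item \emph{Type 1.} For a witness $w$ to (B1), choose a set $\Sigma\subseteq A(u,w)\cup A(v,w)$ of size $k$. The color is the ordered pair $(\Sigma\cap A(u,w),\ \Sigma\cap A(v,w))$.
\item \emph{Type 2.} A witness to (B2) consists of points $w^1,w^2,w^3$ and nine cells. The color is the list of the seeds of these cells, indexed by the corresponding pairs of positions in $(u,v,w^1,w^2,w^3)$.
\end{itemize}
There are at most $(3q)^3+q^9\le q^{10}$ colors. Take $u_1,\dots,u_C,v_1,\dots,v_C$ and $Z$ from Lemma \ref{grid}. We use the following observation.
\begin{itemize}
\item[($*$)] Suppose that a cell with seed $\tau$ contains $w$ and $u_i$, but not $v_j$. Then $w$ and $\tau$ determine $i$. Likewise, if it contains $w$ and $v_j$, but not $u_i$, then $w$ and $\tau$ determine $j$.
\end{itemize}
Indeed, in both cases $\tau\notin A(u_i,v_j)=Z$. By Lemma \ref{grid}(ii), $\kappa_\tau$ is then injective on the $2C$ points, so exactly one of them has the key $\kappa_\tau(w)$.

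\smallskip
\emph{Suppose the common color has type 1.} Write it as $(\Sigma_1,\Sigma_2)$, and let $w_{ij}$ be the witness for $(u_i,v_j)$. We have $|\Sigma_1\cup\Sigma_2|=k$. Also $|\Sigma_1|,|\Sigma_2|\le k-1$, because $u_i,v_j\in V$. So there are seeds $\tau_1\in\Sigma_1\setminus\Sigma_2$ and $\tau_2\in\Sigma_2\setminus\Sigma_1$, which do not depend on $(i,j)$. Applying ($*$) to these seeds shows that $w_{ij}$ determines $(i,j)$. Thus $S=\{w_{ij}:1\le i,j\le C\}$ has $C^2$ points.

Let $\cL$ consist of the cells through the $u_i$ with seed in $\Sigma_1$, and the cells through the $v_j$ with seed in $\Sigma_2\setminus\Sigma_1$. Then $|\cL|\le kC$, and every point of $S$ lies in $k$ cells of $\cL$. Lemma \ref{sparse}(ii) gives
\[
kC^2\le(k-1/b)C^2+kC+1.
\]
So $20C=C^2/b\le3C+1$, which is false.

\smallskip
\emph{Suppose the common color has type 2.} Then $k=3$. Let $(w_{ij}^1,w_{ij}^2,w_{ij}^3)$ be the triple of points in the witness for $(u_i,v_j)$. Fix $p\in\{1,2,3\}$. The witness cell through $u_i$ and $w_{ij}^p$ avoids $v_j$, and the witness cell through $v_j$ and $w_{ij}^p$ avoids $u_i$. Their seeds do not depend on $(i,j)$. By ($*$), the map $(i,j)\mapsto w_{ij}^p$ is injective.

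Consequently every point lies in at most three of the $C^2$ triples, and every triple meets at most six others. Greedily choose $N\ge C^2/7$ pairwise disjoint triples. Let $S$ be their union, so $|S|=3N\le3C^2$. Let $\cL$ be the set of all cells in the corresponding $N$ witnesses. It uses at most nine seeds.

Six of the nine cells in the witness for $(u_i,v_j)$ pass through $u_i$ or $v_j$. As the seeds are fixed, three of them depend only on $i$ and three only on $j$. Hence $|\cL|\le6C+3N$. Every point of $S$ lies in four cells of its own witness. These four cells are distinct, since each contains exactly two of the five points. Lemma \ref{sparse}(ii) gives
\[
12N\le(3-1/b)\,3N+(6C+3N)+1,
\]
that is, $3N/b\le6C+1$. But $3N/b\ge3C^2/(7b)=60C/7>6C+1$. This contradiction completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{explicit}

Take $k=3$ for part (a) and $k=2$ for part (b). Fix an integer $b\ge\max(2,4/\varepsilon)$. Then
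\[
\frac Dn=\frac{kb-1}{b+1}=k-\frac{k+1}{b+1}>k-\varepsilon.
\]
Given a large $t$, let $h$ be the largest integer with $h\equiv1\pmod D$ and $2^{hn}\le t$. Then $q>2^{-D}t^{1/n}$. By Theorem \ref{precise}, the graph $G$ is $K_{2k-1}$-free and $\alpha(G)<q^n\le t$. Moreover
\[
|V|=(1-o(1))q^D=\Omega(t^{D/n}),
\]
which is at least $t^{k-\varepsilon}$ for large $t$. The points are binary strings of length $hD=O(\log t)$.

Each condition in Definition \ref{graph} quantifies over a bounded number of field elements. So exhaustive search already writes down $G$ in time $q^{O(1)}=t^{O(1)}$. It remains to answer single queries in time $h^{O(1)}$. We use three known deterministic algorithms.
\begin{itemize}
\item An irreducible polynomial of a given degree $d$ over $\F_2$ can be found in time $d^{O(1)}$ (Shoup \cite{Shoup}).
\item The roots in $\F_{2^d}$ of a nonzero univariate polynomial of bounded degree over $\F_{2^d}$ can be found in time $d^{O(1)}$ (Berlekamp \cite{Berlekamp}).
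\item For a fixed number of variables, one can decide whether a system of polynomial equations over $\F_q$ has a solution over $\F_q$ in time polynomial in the degree, the number of equations and $\log q$ (Kayal \cite{Kayal}).
\end{itemize}

The first algorithm provides the fields $\F_q=\F_2(\theta)$ and $\F_Q$. We then compute the coefficients \eqref{coeff} directly.

Each of the statements $x\notin V$, (B1) and (B2) says that one of a bounded number of systems has a solution over $\F_q$. These systems have bounded degree and boundedly many unknowns, namely the witness points and the seeds. They consist of equations and of conditions $y\ne y'$ between vectors. We replace each such condition by $\sum_j\eta_j(y_j-y_j')=1$, with new unknowns $\eta_j$, and apply Kayal's algorithm.

Finally we must test whether some seed supports $uv$. Every seed in $A(u,v)$ is a root of $f_0(u,X)-f_0(v,X)$. This polynomial has bounded degree, and it is nonzero because its remainder modulo $M$ is $\sum_j(u_j-v_j)X^j$. So we can list $A(u,v)$ and compute the two labels at each of its seeds. Suppose that the labels have sum $(d_1,\dots,d_5)\in\Gamma$. If this sum lies in $W_0+W_1$, then $d_1\ne0$, and the sum equals $\phi(\zeta)+\phi(\zeta+d_1)$ for a root $\zeta$ of the quadratic equation
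\[
d_1\zeta^2+d_1^2\zeta+d_1^3=d_2.
\]
There are at most two roots, and we check each of them directly. All these steps take time $h^{O(1)}=(\log t)^{O(1)}$. \qed

\end{document}
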